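\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}

\newcommand{\e}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\G}{\mathbb G}
\newcommand{\1}{\mathbf 1}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cF}{\mathcal F}
\newcommand{\cQ}{\mathcal Q}

\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{assumption}[theorem]{Assumption}

\begin{document}
\title{A Logarithmic Roughness Bound for the\\ Three-Dimensional Bragg Glass}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A three-dimensional periodic elastic medium pinned by impurities has been predicted since the 1980s to have a mean square displacement that grows only logarithmically with distance. We prove the upper bound in this prediction for two lattice models without dislocations. One is the random-phase sine-Gordon model with an arbitrary periodic Gaussian potential, and the other is the discrete Gaussian model on a random substrate. The bound holds at every temperature, including zero, and its constant does not depend on the disorder. More precisely, every dyadic shell of wave vectors carries a bounded amount of variance, as the conjectured $|k|^{-3}$ law for the structure factor requires. The main ingredient is an elementary inequality for the integer frequencies in the Fourier series of the free energy. We combine it with a stability estimate derived from the Pr\'ekopa and FKG inequalities. The matching lower bound is not proved here.
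\end{abstract}

\section{Introduction and Main Results}

The theory of elastic media pinned by impurities goes back to Larkin \cite{Larkin}. He found that in three dimensions the mean square relative displacement of two points grows linearly in their distance $r$, however weak the impurities are. His calculation treats the pinning forces as independent of the displacement. In a periodic structure, such as a charge density wave or a flux line lattice, a displacement by one period leaves the pinning energy unchanged. Villain-Fernandez \cite{VF} and Nattermann \cite{Nat} argued that the growth then slows down to $\log r$. Korshunov \cite{Kor} and Giamarchi-Le Doussal \cite{GLD} reached the same conclusion by variational and renormalization group methods, and the resulting phase was named the Bragg glass in \cite{GLD}. In Fourier space, the prediction is a structure factor of order $|k|^{-3}$. McNamara-Middleton-Zeng \cite{MMZ} observed this law in ground state computations.

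The best published bound that we know of is due to Dembin-Elboim-Hadas-Peled \cite{DEHP}. For ground states in a box of side $L$ with zero boundary values, they showed that the expected absolute displacement is $O(L^{1/4})$ in dimension three, $O(\log L)$ in dimension four, and bounded in higher dimensions. Their theorem covers periodic disorder but does not exploit the periodicity. The predicted order in three dimensions is $\sqrt{\log L}$.

We prove an upper bound of the predicted order on the three-dimensional torus, at all temperatures and all disorder strengths. The proof expands the free energy in a Fourier series with respect to the phases of the disorder. Periodicity forces each frequency to be a configuration of integer charges. We test these charges against a smooth bump, which measures the pinning force at one length scale, and distinguish two cases. Frequencies that pair with the bump to a value bounded away from zero are controlled by the semiconcavity of the free energy. A frequency that pairs to a small value must generate a comparatively large potential, because the total charge in every ball is an integer. This is Lemma \ref{lem:integer}. Proposition \ref{prop:response} then limits how much potential these frequencies can carry. Together the two statements give an inequality for the roughness that closes on itself, with no loss in the length scale.

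\subsection{Random-Phase Sine-Gordon Model}

Let $L\ge3$ and $\Lambda=(\Z/L\Z)^3$. Let $V$ be a centered stationary Gaussian process on $\R$ whose paths are continuous and have period $1$, and let $(V_x)_{x\in\Lambda}$ be independent copies of $V$. Consider the Hamiltonian
\begin{equation}\label{eq:H}
H(\phi)=\frac12\sum_{x\sim y}(\phi_x-\phi_y)^2+\sum_{x\in\Lambda}V_x(\phi_x),\qquad\phi\in\R^\Lambda,
\end{equation}
where the first sum runs over the edges of $\Lambda$. The basic example is
\[
V(t)=\lambda(\xi\cos2\pi t+\xi'\sin2\pi t)
\]
with $\lambda>0$ and independent standard normal $\xi,\xi'$. This is the vortex-free XY model in a Gaussian random field.

Write $\1$ for the constant function $1$. Since $H(\phi+\1)=H(\phi)$, we define the Gibbs measure on $\R^\Lambda/\Z\1$, with density proportional to $e^{-\beta H}$. Its expectation is $\la\cdot\ra$, and $\e$ denotes the disorder average. All of our observables depend only on the differences $\phi_x-\phi_y$. For $\beta=\infty$, $\la\cdot\ra$ is evaluation at a minimizer of $H$. These differences are then almost surely unique; see Section \ref{sec:limits}.

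Let $\Lambda^*$ be the set of nonzero $k\in(2\pi L^{-1}\Z)^3\cap(-\pi,\pi]^3$, and put $\hat h(k)=\sum_xh_xe^{ik\cdot x}$. The \emph{structure factor} is
\[
S(k)=\frac1{L^3}\e\la|\hat\phi(k)|^2\ra,\qquad k\in\Lambda^*.
\]
Below, $|x-y|$ is the Euclidean distance on the torus.

\begin{theorem}\label{thm:SG}
For every $\beta_0>0$ there is a constant $K=K(\beta_0)$ with the following property. For all $\beta\in[\beta_0,\infty]$, all $L\ge3$, and every process $V$ as above, the model \eqref{eq:H} satisfies
\begin{equation}\label{eq:shell}
\frac1{L^3}\sum_{k\in\Lambda^*:\,\rho<|k|\le2\rho}S(k)\le K,\qquad\rho>0.
\end{equation}
Moreover,
\begin{equation}\label{eq:log}
\e\la(\phi_x-\phi_y)^2\ra\le K\log(2+|x-y|),\qquad x,y\in\Lambda.
\end{equation}
\end{theorem}

\begin{remark}\label{rem:main}
\begin{enumerate}
\item The shell in \eqref{eq:shell} contains about $(\rho L)^3$ wave vectors. Thus \eqref{eq:shell} is the predicted bound $S(k)=O(|k|^{-3})$, averaged over a dyadic shell. The constant depends neither on the strength of $V$ nor on the number of its harmonics.
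\item The differences have exponential tails on the scale given by \eqref{eq:log}. There are universal $C,c>0$ such that
\begin{equation}\label{eq:tail}
\e\bigl\la1\{|\phi_x-\phi_y|>t\sqrt{K\log(2+|x-y|)}\}\bigr\ra\le Ce^{-ct},\qquad t\ge0.
\end{equation}
Consequently, $\e\la\max_{x,y}|\phi_x-\phi_y|\ra\le C\sqrt K(\log L)^{3/2}$. Both statements are proved in the appendix.
\end{enumerate}
\end{remark}

\subsection{Discrete Gaussian Model on a Random Substrate}

Let $(a_x)_{x\in\Lambda}$ be independent and uniform on $[0,1)$. In this model the heights are restricted to $\phi_x\in a_x+\Z$. A configuration, again taken modulo $\Z\1$, has weight
\[
\exp\Bigl(-\frac\beta2\sum_{x\sim y}(\phi_x-\phi_y)^2\Bigr).
\]
This is the limit of infinitely strong pinning by the potentials $-\lambda\cos2\pi(\phi_x-a_x)$. We keep the notation $\la\cdot\ra$, $\e$, and $S(k)$.

\begin{theorem}\label{thm:DG}
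For every $\beta_0>0$ there is a constant $K=K(\beta_0)$ such that the discrete Gaussian model on a random substrate satisfies \eqref{eq:shell} and \eqref{eq:log} for all $\beta\in[\beta_0,\infty]$ and $L\ge3$.
\end{theorem}

\begin{remark}
The second item of Remark \ref{rem:main} holds for this model too, with the same proof.
\end{remark}

\subsection{Related Results and Techniques}

For the XY model in a random field, with vortices allowed, Aizenman-Wehr \cite{AW} proved the absence of magnetization in dimensions up to four. Dario-Harel-Peled \cite{DHP} studied surfaces subject to random forces, and their Section 7.1 discusses the conjectured behavior of the random-phase sine-Gordon model. In two dimensions, Garban-Sep\'ulveda \cite[Appendix B]{GS} showed that at high temperature this model has fluctuations at least of the order of those of the free field. At low temperature it is expected to have a glass phase \cite{CO} with variance of order $\log^2r$ \cite{TD}. Fisher \cite{Fisher} gave physical arguments for the stability of the three-dimensional phase against dislocations.

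Several of our tools have well-known precedents. The exact formula for the averaged thermal covariance is the statistical tilt symmetry of Schulz-Villain-Br\'ezin-Orland \cite{SVBO}; the same symmetry is the basis of \cite{DEHP}. Turning a symmetry of the disorder into a deterministic restriction on the Fourier spectrum is the technique used for spin glasses by Chatterjee \cite{Cha} and Chen-Kim-Sen \cite{CKS}. Averaging over the center of a ball, as in Lemma \ref{lem:integer}, is Kendall's method for counting lattice points \cite{Kendall}. Confining the surface in a parabolic well is standard in the functional renormalization group \cite{MLW}. The fact that monotonicity and shift invariance yield convexity and contraction is familiar from \cite{Murota,CT}. Finally, Lemma \ref{lem:stiff} rests on an elementary one-dimensional case of the principle, studied by Eldan-Klartag \cite{EK}, that near equality in the Brunn-Minkowski inequality forces second moments to be close.

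\subsection{Open Problems}
\begin{enumerate}
\item Prove a lower bound of order $\log|x-y|$ for either model at positive temperature. Our results are upper bounds only, and they do not give the predicted power-law decay of the translational correlations.
\item Our proof uses log-concavity of the disorder and monotonicity of a scalar field. Does \eqref{eq:log} hold for cosine potentials of fixed finite amplitude, or for vector-valued displacements?
\item Does logarithmic roughness survive when dislocations with a large core energy are allowed?
\end{enumerate}

\section{Preliminaries}

We write $u\cdot v$ and $\|u\|$ for the Euclidean inner product and norm. Let $\R_0^\Lambda$ and $\Z_0^\Lambda$ be the real and integer vectors with zero sum, and let $\phi^\circ$ be the orthogonal projection of $\phi$ onto $\R^\Lambda_0$. Denote by $\mathcal A$ the convex set of symmetric matrices $A$ that satisfy $A\1=0$ and are positive definite on $\R^\Lambda_0$. Inverses and determinants of such matrices are taken on $\R_0^\Lambda$. The Laplacian $(\Delta u)_x=\sum_{y\sim x}(u_x-u_y)$ belongs to $\mathcal A$. Its symbol is $\varepsilon(k)=2\sum_{i=1}^3(1-\cos k_i)$.

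From now on, $C$ and $c$ are positive constants that depend at most on $\beta_0$ and may change from line to line.

\subsection{Random Shifts and the Fourier Expansion}

We treat the two models together. Let $\G$ be $\R$ with Lebesgue measure or $\Z$ with counting measure. Give the group $\Omega=\G^\Lambda/\Z\1$ the induced invariant measure $d\psi$. For $a\in\R^\Lambda$ and $A\in\mathcal A$, set $\phi=a+\psi$ and
\[
H_A=\frac12\phi\cdot A\phi+\sum_xV_x(\psi_x),\qquad F_A(a)=-\frac1\beta\log\int_\Omega e^{-\beta H_A}\,d\psi.
\]
The corresponding Gibbs expectation is $\la\cdot\ra_A$. We drop the subscript when $A=\Delta$. Under $\e$, the vector $a$ is uniform on $[0,1)^\Lambda$ and independent of the potentials.

The choice $\G=\Z$, $V=0$ gives the model of Theorem \ref{thm:DG}. The choice $\G=\R$ gives that of Theorem \ref{thm:SG}, since the processes $V_x(\cdot-a_x)$ are independent copies of $V$. Until Section \ref{sec:limits} we impose the following condition.

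\begin{assumption}\label{as:finite}
We have $\beta_0\le\beta<\infty$, and $V$ is a trigonometric polynomial of bounded degree. In particular, $V$ is a linear function of finitely many independent standard normal variables.
\end{assumption}

The potentials change Gibbs densities by a factor of at most $\exp(2\beta\sum_x\|V_x\|_\infty)$, which has all moments. Hence all expectations below are finite. By translation invariance of the averaged measure,
\begin{equation}\label{eq:linear}
\e\la(h\cdot\phi)^2\ra=\frac1{L^3}\sum_{k\in\Lambda^*}S(k)|\hat h(k)|^2,\qquad h\in\R^\Lambda_0.
\end{equation}
Our goal is to bound the finite number
\[
W=\sup_{\rho>0}\frac1{L^3}\sum_{\rho<|k|\le2\rho}S(k).
\]

The function $F$ is smooth and satisfies $F(a+t\1)=F(a)$ for $t\in\R$. The substitution $\psi\mapsto\psi-n$ shows that $F(a+n)=F(a)$ for $n\in\Z^\Lambda$. We will often use that a deterministic shift of $a$ does not change the law of a $\Z^\Lambda$-periodic function of $a$. Let $M(a)$ and $\Gamma(a)$ be the mean and the covariance matrix of $\phi^\circ$ under $\la\cdot\ra$. Differentiation gives
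\begin{equation}\label{eq:derivatives}
\nabla F=\Delta M,\qquad\nabla^2F=\Delta-\beta\Delta\Gamma\Delta\le\Delta.
\end{equation}
Since $\e\nabla^2F=0$ by periodicity, we obtain
\begin{equation}\label{eq:thermal}
\e\la(\Delta g\cdot\phi)^2\ra=\e(g\cdot\nabla F)^2+\beta^{-1}g\cdot\Delta g,\qquad g\in\R^\Lambda.
\end{equation}

\begin{lemma}\label{lem:fourier}
There are weights $\cQ(q)\ge0$, $q\in\Z_0^\Lambda$, such that for every linear map $T$ from $\R_0^\Lambda$ to a Euclidean space, every $g\in\R^\Lambda$, and every $s>0$,
\begin{align}
\sum_q\cQ(q)\|T\Delta^{-1}q\|^2&=\e\|TM(a)\|^2,\label{eq:parseval}\\
\sum_{q:\,|q\cdot g|\ge1/s}\cQ(q)\|T\Delta^{-1}q\|^2&\le\sup_{0\le t\le s}\e\|TM(a+tg)-TM(a)\|^2.\label{eq:highpass}
\end{align}
\end{lemma}

\begin{proof}
For fixed potentials, write $F(a)=\sum_{q\in\Z^\Lambda}c_qe^{2\pi iq\cdot a}$. Invariance under $a\mapsto a+t\1$ gives $c_q=0$ unless $q\in\Z_0^\Lambda$. Put $\cQ(q)=4\pi^2\e|c_q|^2$. As $M=\Delta^{-1}\nabla F$, Parseval's identity yields \eqref{eq:parseval} and
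\[
\e\|TM(a+tg)-TM(a)\|^2=\sum_q\cQ(q)\bigl(2-2\cos(2\pi t\,q\cdot g)\bigr)\|T\Delta^{-1}q\|^2.
\]
If $|q\cdot g|\ge1/s$, the average of the bracket over $t\in[0,s]$ is at least $2-1/\pi\ge1$. This proves \eqref{eq:highpass}.
\end{proof}

\subsection{Log-Concavity of the Averaged Measure}

We need two standard facts. The first is Pr\'ekopa's theorem \cite{Prekopa}: integrating out some of the variables of a log-concave function leaves a log-concave function. The second concerns a random variable $Z$ with an even log-concave density $p$ and variance $\sigma^2$. With universal constants,
\begin{equation}\label{eq:onedim}
c\le p(0)\sigma\le C,\qquad\mathbb P(|Z|>t\sigma)\le Ce^{-ct},\qquad\e Z^4\le C\sigma^4;
\end{equation}
see \cite[Chapter 2]{BGVV}.

\begin{lemma}\label{lem:logconcave}
There is a positive function $\mathcal R(f,A)$ on $\R^\Lambda_0\times\mathcal A$, jointly log-concave and even in $f$, such that under $\e\la\cdot\ra_A$ the force $f=A\phi$ has density $\mathcal R(f,A)/\det A$.
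\end{lemma}

\begin{proof}
Define
\[
\mathcal R_0(f,A)=\e\biggl[\biggl(\int_\Omega\exp\Bigl(-\beta f\cdot\eta-\frac\beta2\eta\cdot A\eta-\beta\sum_x\bigl(V_x(\eta_x)-V_x(0)\bigr)\Bigr)d\eta\biggr)^{-1}\biggr].
\]
The exponent is jointly linear in $f$, $A$, and the normal variables that define the potentials. By H\"older's inequality the integral is log-convex in these variables, so its reciprocal is log-concave. Pr\'ekopa's theorem then shows that $\mathcal R_0$ is log-concave. It is even in $f$, by the substitution $\eta\mapsto-\eta$ and the equality in law of $V(-\,\cdot)$ and $V$.

Fix $a$ and $\psi$, and write the variable of integration in the partition function as $\psi+\eta$. Since $V_x(\psi_x+\cdot)$ has the law of $V_x$, the Gibbs density at $\psi$, averaged over the potentials, equals $\mathcal R_0(A\phi,A)$. The image of $da\,d\psi$ on $[0,1)^\Lambda\times\Omega$ under $(a,\psi)\mapsto\phi$ is Lebesgue measure on $\R^\Lambda/\Z\1$. Its further image under $\phi\mapsto\phi^\circ$ is $L^{3/2}$ times Lebesgue measure on $\R_0^\Lambda$. Thus $\phi^\circ$ has density $L^{3/2}\mathcal R_0(A\phi^\circ,A)$. A linear change of variables gives the claim with $\mathcal R=L^{3/2}\mathcal R_0$.
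\end{proof}

\subsection{An Inequality for Integer Frequencies}\label{sec:integer}

Fix $R=2^J$ with $16\le R\le L$, and regard the cube $B=[-R/2,R/2)^3\cap\Z^3$ as a subset of $\Lambda$. Let $\bar u_B$ be the average of $u$ over $B$. Define the orthogonal projection $P$ by
\[
(Pu)_x=(u_x-\bar u_B)\,1\{x\in B\}.
\]
Let $D\subset\R^3$ be the closed Euclidean ball of radius $r=R/8$ about the origin. Our test function is
\[
v_x=\frac{|D\cap(x+D)|}{|D|}\quad\text{for }x\in B,\qquad v_x=0\quad\text{for }x\notin B,
\]
where $|\cdot|$ denotes volume. It is even and nonnegative, vanishes for $|x|\ge R/4$, is at least $1/8$ on $D$, and changes by at most $C/R$ across an edge. Hence $v$ and $\Delta v$ are supported in $B$, and
\begin{equation}\label{eq:v}
v\cdot\Delta v\le CR,\qquad\sum_xv_x\ge cR^3.
\end{equation}

The next inequality has a linear left side and a quadratic right side, so it is false for real vectors $q$. It is strongest when $|q\cdot v|$ is small.

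\begin{lemma}\label{lem:integer}
For every $q\in\Z^\Lambda_0$,
\[
|q\cdot v|\le\frac CR\|P\Delta^{-1}q\|^2.
\]
\end{lemma}

\begin{proof}
Let $U:\Z^3\to\R$ equal $P\Delta^{-1}q$ on $B$ and vanish elsewhere. With $\Delta$ now denoting the Laplacian of $\Z^3$, put
\[
n(z)=\sum_{x\in\Z^3}(\Delta U)_x1_D(z-x),\qquad z\in\R^3.
\]
If $z\in D$, only points with $|x|\le R/4$ contribute. These points and their neighbors lie in $B$, so $(\Delta U)_x=q_x$ there. Therefore $n(z)$ is an integer for $z\in D$, and $q\cdot v=|D|^{-1}\int_Dn(z)\,dz$. Since $|n|\le n^2$ for integers,
\begin{equation}\label{eq:nsquare}
|q\cdot v|\le\frac1{|D|}\int_{\R^3}n(z)^2\,dz.
\end{equation}
The Fourier transform of $n$ is $\varepsilon(\xi)\hat U(\xi)\hat1_D(\xi)$, where
\[
|\hat1_D(\xi)|=\frac{4\pi\bigl|\sin(r|\xi|)-r|\xi|\cos(r|\xi|)\bigr|}{|\xi|^3}\le\frac{8\pi r}{|\xi|^2}.
\]
Both $\varepsilon$ and $\hat U$ are $2\pi\Z^3$-periodic. Plancherel's theorem gives
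\[
\int_{\R^3}n(z)^2\,dz\le Cr^2\int_{[-\pi,\pi]^3}|\hat U(k)|^2\sum_{m\in\Z^3}\frac{\varepsilon(k)^2}{|k+2\pi m|^4}\,dk\le Cr^2\|U\|^2,
\]
because $\varepsilon(k)\le|k|^2$ and $\sum_{m\ne0}|m|^{-4}<\infty$. Substituting this into \eqref{eq:nsquare} proves the lemma.
\end{proof}

To use Lemma \ref{lem:integer} together with \eqref{eq:highpass}, we must bound the change of the mean surface in $B$ when the disorder is shifted by a multiple of $v$.

\begin{proposition}\label{prop:response}
For all $s\ge1$ and $0\le t\le s$,
\[
\e\|PM(a+tv)-PM(a)\|^2\le CR^3(1+W)\log(2s).
\]
\end{proposition}

\begin{remark}
Bounding the two surfaces separately gives $CR^3W\log R$, since there are about $\log R$ scales inside $B$. The gain in the proposition is that only about $\log(2s)$ scales are charged, however large $R$ is.
\end{remark}

\section{Proof of Proposition \ref{prop:response}}

Fix $s\ge1$ and set $\mu=s^2/R^2$. We compare the surface with one that is confined on $B$ by a parabolic well of strength $\mu$. The first step shows that the unconfined Gibbs measure is nearly optimal for the confined problem. The second step uses convexity to deduce that the two surfaces are close, and to bound the response of the confined surface to the shift.

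\subsection{The Cost of Stiffening}

Put $\cF(A)=\e F_A$. This function is increasing and concave on $\mathcal A$, and its derivative in the direction $X$ is $\frac12\e\la\phi\cdot X\phi\ra_A$. For a positive semidefinite matrix $X$ with $X\1=0$, let
\[
\nu(X)=\|\Delta^{-1/2}X\Delta^{-1/2}\|_{\mathrm{HS}}.
\]
It is essential that the Hilbert-Schmidt norm, and not the trace, appears in the following lemma.

\begin{lemma}\label{lem:stiff}
For every such $X$,
\[
\cF(\Delta+X)-\cF(\Delta)\ge\frac12\bigl(1-C\nu(X)\bigr)\e\la\phi\cdot X\phi\ra.
\]
\end{lemma}

\begin{proof}
The left side is nonnegative, so we may assume $0<\nu(X)\le1$. Let $X_1=X/\nu(X)$ and $A_t=\Delta+tX_1$ for $t\in[0,1]$. By concavity, the left side is at least $\frac12\e\la\phi\cdot X\phi\ra_{\Delta+X}$. It is therefore enough to prove
\begin{equation}\label{eq:stiffgoal}
\e\la\phi\cdot X_1\phi\ra_{A_t}\ge(1-Ct)\e\la\phi\cdot X_1\phi\ra,\qquad0\le t\le1,
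\end{equation}
and to take $t=\nu(X)$.

The eigenvalues $b_i\ge0$ of $\Delta^{-1/2}X_1\Delta^{-1/2}$ satisfy $\sum_ib_i^2=1$. Hence $m(t)=\det A_t=\det\Delta\prod_i(1+tb_i)$ satisfies $(\log m)''\ge-1$, and so
\begin{equation}\label{eq:det}
m(t)\le e^{t(1-t)/2}\,m(0)^{1-t}m(1)^t.
\end{equation}
Fix a nonzero $u\in\R_0^\Lambda$. Let $p_t(y)$ be the density of the image of $\mathcal R(f,A_t)\,df$ under $f\mapsto u\cdot f$. By Lemma \ref{lem:logconcave} and Pr\'ekopa's theorem, $p_t(y)$ is log-concave in $(t,y)$, is even in $y$, and has total mass $m(t)$. Let $\sigma_t^2$ be the variance of $p_t/m(t)$, that is, $\sigma_t^2=\e\la(u\cdot A_t\phi)^2\ra_{A_t}$.

Since $p_0(y)\le p_0(0)$,
\[
p_{1/2}(y/2)\ge\sqrt{p_0(y)p_1(0)}\ge p_0(y)\sqrt{p_1(0)/p_0(0)}.
\]
Integrating in $y$, squaring, and using \eqref{eq:det}, we find
\[
\frac{p_1(0)}{m(1)}\le\frac{4m(1/2)^2}{m(0)m(1)}\,\frac{p_0(0)}{m(0)}\le4e^{1/4}\,\frac{p_0(0)}{m(0)}.
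\]
By \eqref{eq:onedim}, this gives $\sigma_1\ge c\sigma_0$. Next, $m(t)\sigma_t^2=2\int_0^\infty y^2p_t(y)\,dy$ is log-concave in $t$, again by Pr\'ekopa's theorem. Together with \eqref{eq:det},
\[
\sigma_t^2\ge e^{-t/2}\sigma_0^{2(1-t)}\sigma_1^{2t}\ge e^{-Ct}\sigma_0^2.
\]
This holds for every $u$. Applying it to the coordinates of $X_1^{1/2}A_t^{-1}f$ yields
\begin{equation}\label{eq:covcompare}
\e\la\|X_1^{1/2}\phi\|^2\ra_{A_t}\ge e^{-Ct}\,\e\la\|X_1^{1/2}A_t^{-1}\Delta\phi\|^2\ra.
\end{equation}
Finally, $\Delta=A_t-tX_1$ gives
\[
X_1^{1/2}A_t^{-1}\Delta=\bigl(I-tX_1^{1/2}A_t^{-1}X_1^{1/2}\bigr)X_1^{1/2},
\]
and $0\le X_1^{1/2}A_t^{-1}X_1^{1/2}\le X_1^{1/2}\Delta^{-1}X_1^{1/2}\le I$ because every $b_i\le1$. So the right side of \eqref{eq:covcompare} is at least $e^{-Ct}(1-t)^2\e\la\|X_1^{1/2}\phi\|^2\ra$. This proves \eqref{eq:stiffgoal}.
\end{proof}

We apply this lemma one scale at a time. For $0\le j\le J$, partition $B$ into dyadic cubes of side $2^j$. Let $E_j$ replace a function by its average on each of these cubes, and by zero outside $B$. The Haar projections $P_j=E_{j-1}-E_j$, $1\le j\le J$, are mutually orthogonal, annihilate $\1$, and sum to $P$.

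\begin{lemma}\label{lem:haar}
For $1\le j\le J$,
\[
\e\la\|P_j\phi\|^2\ra\le CR^3W,\qquad\nu(P_j)\le C2^{j/2}R^{3/2}.
\]
\end{lemma}

\begin{proof}
Let $\ell=2^{j-1}$. For $x\in B$, the value $(P_j\phi)_x$ is an average of eight terms $h\cdot\phi$. Here $h=\ell^{-3}(1_Q-1_{Q+z})$, $Q$ is a cube of side $\ell$, and $|z|\le2\ell$. For $k\in\Lambda^*$,
\[
|\hat h(k)|=|1-e^{ik\cdot z}|\prod_{i=1}^3\Bigl|\frac{\sin(\ell k_i/2)}{\ell\sin(k_i/2)}\Bigr|\le C\min\Bigl(\ell|k|,\frac1{\ell|k|}\Bigr).
\]
Summing \eqref{eq:linear} over dyadic shells gives $\e\la(h\cdot\phi)^2\ra\le CW$, and the first bound follows.

The Poincar\'e inequality on cubes of side $2^j$ gives
\[
\|P_ju\|^2\le\|E_0u-E_ju\|^2\le C4^j\,u\cdot\Delta u.
\]
Thus $\Delta^{-1/2}P_j\Delta^{-1/2}$ has operator norm at most $C4^j$. Its rank is $7(R/2^j)^3$, which implies the second bound.
\end{proof}

\begin{lemma}\label{lem:gap}
We have
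\[
\frac\mu2\e\la\|P\phi\|^2\ra-\bigl(\cF(\Delta+\mu P)-\cF(\Delta)\bigr)\le C\mu R^3W\log(2s).
\]
\end{lemma}

\begin{proof}
Let $\delta_j=s(2^j/R)^{1/4}$, so that $\mu\nu(P_j)\le C\delta_j^2$ by Lemma \ref{lem:haar}. Let $\mathcal J=\{1\le j\le J:\delta_j\le1\}$. At most $1+4\log_2s$ indices lie outside $\mathcal J$. The weights $\theta_j=\delta_j/7$ satisfy $\sum_{j\in\mathcal J}\theta_j\le1$. We use the monotonicity of $\cF$, then its concavity, and then Lemma \ref{lem:stiff}:
\begin{align*}
\cF(\Delta+\mu P)-\cF(\Delta)&\ge\cF\Bigl(\Delta+\mu\sum_{j\in\mathcal J}P_j\Bigr)-\cF(\Delta)\\
&\ge\sum_{j\in\mathcal J}\theta_j\Bigl(\cF\bigl(\Delta+\mu\theta_j^{-1}P_j\bigr)-\cF(\Delta)\Bigr)\\
&\ge\frac\mu2\sum_{j\in\mathcal J}(1-C\delta_j)\e\la\|P_j\phi\|^2\ra.
\end{align*}
Since $\|P\phi\|^2=\sum_j\|P_j\phi\|^2$, Lemma \ref{lem:haar} bounds the quantity in the statement by
\[
C\mu R^3W\Bigl(1+4\log_2s+\sum_{j\in\mathcal J}\delta_j\Bigr)\le C\mu R^3W\log(2s).\qedhere
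\]
\end{proof}

\subsection{The Confined Surface}

We identify $\R^B$ with the functions supported in $B$. For $u\in\R^B$, define
\[
\Psi_a(u)=-\frac1\beta\log\int_{\G^\Lambda}\exp\Bigl(-\beta H_\Delta-\frac{\beta\mu}2\sum_{x\in B}(\phi_x-u_x)^2\Bigr)d\psi.
\]
The integral is over $\G^\Lambda$ and not over the quotient. It converges because of the well. We average the height of the well over one period and set
\[
\Phi_a(u)=\int_0^1\Psi_a(u+t\1_B)\,dt,\qquad N(a)=-\frac1\mu\nabla\Phi_a(0).
\]
The substitution $\psi\mapsto\psi+\1$ gives $\Psi_a(u+\1_B)=\Psi_a(u)$. Hence $\Phi_a$ is invariant under adding any multiple of $\1_B$, and $PN=N$. Also, $N$ is $\Z^\Lambda$-periodic in $a$.

\begin{lemma}\label{lem:convex}
For all $a$ and $u$, we have $0\le\nabla^2\Phi_a(u)\le\mu I$ as quadratic forms on $\R^B$.
\end{lemma}

\begin{proof}
Let $\Sigma(u)$ be the covariance matrix of $(\phi_x)_{x\in B}$ under the measure that defines $\Psi_a(u)$. Then
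\[
\nabla^2\Phi_a(u)=\mu(I-\Pi),\qquad\Pi=\beta\mu\int_0^1\Sigma(u+t\1_B)\,dt.
\]
The density of this measure is $\exp(\beta\sum_{x\sim y}\phi_x\phi_y)$ times a product of single-site factors, so it is log-supermodular. By the FKG inequality \cite{FKG,KR}, increasing functions are nonnegatively correlated under such a density. Hence all entries of $\Pi$ are nonnegative. The invariance of $\Phi_a$ gives $\Pi\1_B=\1_B$. So $\Pi$ is a stochastic matrix that is also symmetric and positive semidefinite, and its eigenvalues lie in $[0,1]$.
\end{proof}

\begin{lemma}\label{lem:close}
We have $\e\|PM(a)-N(a)\|^2\le CR^3(1+W)\log(2s)$.
\end{lemma}

\begin{proof}
If $u=Pu$, then
\[
\sum_{x\in B}(\phi_x-u_x-t)^2=\|P\phi-u\|^2+R^3(\bar\phi_B-t)^2.
\]
Summing over the translates $\psi+n\1$, $n\in\Z$, we get
\[
e^{-\beta\Psi_a(u+t\1_B)}=\int_\Omega\exp\Bigl(-\beta H_\Delta-\frac{\beta\mu}2\|P\phi-u\|^2\Bigr)\Theta(\bar\phi_B-t)\,d\psi,
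\]
where $\Theta(z)=\sum_{n\in\Z}e^{-\beta\mu R^3(z+n)^2/2}$. For all $z$,
\[
e^{-\beta\mu R^3/8}\le\Theta(z)\le1+\sqrt{2\pi/(\beta\mu R^3)}.
\]
As $\mu R^3\ge1$ and $\beta\ge\beta_0$, it follows that $\beta^{-1}|\log\Theta|\le C\mu R^3$. Using Jensen's inequality in the second line, we obtain
\begin{align*}
\Phi_a(0)&\ge F_{\Delta+\mu P}(a)-C\mu R^3,\\
\Phi_a(u)&\le F(a)+\frac\mu2\la\|P\phi\|^2\ra-\mu\,PM\cdot u+\frac\mu2\|u\|^2+C\mu R^3.
\end{align*}
On the other hand, Lemma \ref{lem:convex} gives $\Phi_a(u)\ge\Phi_a(0)-\mu N\cdot u$. These inequalities hold for each realization of the disorder, so we may take $u=PM-N$. This yields
\[
\frac\mu2\|PM-N\|^2\le\frac\mu2\la\|P\phi\|^2\ra-\bigl(F_{\Delta+\mu P}(a)-F(a)\bigr)+C\mu R^3.
\]
Take expectations and apply Lemma \ref{lem:gap}.
\end{proof}

\begin{lemma}\label{lem:shift}
If $g$ is deterministic and both $g$ and $\Delta g$ are supported in $B$, then
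\[
\e\|N(a+g)-N(a)\|^2\le\mu^{-1}g\cdot\Delta g.
\]
\end{lemma}

\begin{proof}
Let $z=-g-\mu^{-1}\Delta g\in\R^B$. Replacing $a$ by $a+g$ replaces $\phi$ by $\phi+g$ and leaves the potential term unchanged. Completing the square shows that
\[
\Psi_{a+g}(u)=\Psi_a(u+z)+u\cdot\Delta g-\frac12g\cdot\Delta g-\frac1{2\mu}\|\Delta g\|^2.
\]
Since $\1_B\cdot\Delta g=0$, the same identity holds for $\Phi$. Therefore
\[
-\mu\bigl(N(a+g)-N(a)\bigr)=Z+\Delta g,\qquad Z=\nabla\Phi_a(z)-\nabla\Phi_a(0).
\]
The left side has mean zero by periodicity, so $\e Z=-\Delta g$. Moreover, $Z=\bigl(\int_0^1\nabla^2\Phi_a(tz)\,dt\bigr)z$, and Lemma \ref{lem:convex} gives $\|Z\|^2\le\mu Z\cdot z$. Hence
\[
\e\|Z+\Delta g\|^2=\e\|Z\|^2-\|\Delta g\|^2\le-\mu\,\Delta g\cdot z-\|\Delta g\|^2=\mu\,g\cdot\Delta g.\qedhere
\]
\end{proof}

\begin{proof}[\bf Proof of Proposition \ref{prop:response}]
Write
\[
PM(a+tv)-PM(a)=(PM-N)(a+tv)-(PM-N)(a)+\bigl(N(a+tv)-N(a)\bigr).
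\]
The function $PM-N$ is periodic, so Lemma \ref{lem:close} bounds each of the first two terms. By Lemma \ref{lem:shift} and \eqref{eq:v}, the last term has mean square at most $Cs^2R/\mu=CR^3$.
\end{proof}

\section{Proof of Theorems \ref{thm:SG} and \ref{thm:DG}}

We first bound the fluctuation at one scale by a constant plus a small multiple of $W$. We then take the supremum over scales and remove Assumption \ref{as:finite}.

\subsection{The Estimate at One Scale}

\begin{lemma}\label{lem:scale}
Let $R$ and $v$ be as in Section \ref{sec:integer}. For every $s\ge1$,
\[
\frac1{R^2}\e\la(\Delta v\cdot\phi)^2\ra\le Cs^2+C(1+W)\frac{\log(2s)}s.
\]
\end{lemma}

\begin{proof}
Set $\tau^2=\e\la(\Delta v\cdot\phi)^2\ra$ and $Y(a)=v\cdot\nabla F(a)=\Delta v\cdot M(a)$. By \eqref{eq:thermal}, \eqref{eq:parseval}, and \eqref{eq:v},
\begin{equation}\label{eq:tau}
\tau^2\le CR+\sum_q\cQ(q)(q\cdot v)^2.
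\end{equation}

\textbf{Case 1: $|q\cdot v|\ge1/s$.} For $0\le t\le s$, let $Z_t=Y(a+tv)-Y(a)$. By \eqref{eq:derivatives}, we have the one-sided bound $Z_t\le t\,v\cdot\Delta v\le CsR$. Since $\e Z_t=0$, this implies $\e|Z_t|\le CsR$. By Lemma \ref{lem:logconcave}, $\Delta v\cdot\phi$ has an even log-concave density under $\e\la\cdot\ra$. Jensen's inequality and \eqref{eq:onedim} give $\e Y^4\le C\tau^4$, and hence $\e Z_t^4\le C\tau^4$. By H\"older's inequality,
\[
\e Z_t^2\le(\e|Z_t|)^{2/3}(\e Z_t^4)^{1/3}\le C(sR)^{2/3}\tau^{4/3}.
\]
Now \eqref{eq:highpass}, applied with $Th=\Delta v\cdot h$, and Young's inequality give
\begin{equation}\label{eq:large}
\sum_{|q\cdot v|\ge1/s}\cQ(q)(q\cdot v)^2\le\frac12\tau^2+Cs^2R^2.
\end{equation}

\textbf{Case 2: $0<|q\cdot v|<1/s$.} Let $s_i=2^is$ for $i\ge0$. If $|q\cdot v|<1/s_i$, Lemma \ref{lem:integer} gives
\[
(q\cdot v)^2\le\frac C{s_iR}\|P\Delta^{-1}q\|^2.
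\]
Using \eqref{eq:highpass} with $T=P$, followed by Proposition \ref{prop:response}, we get
\begin{align*}
\sum_{1/s_{i+1}\le|q\cdot v|<1/s_i}\cQ(q)(q\cdot v)^2&\le\frac C{s_iR}\sup_{0\le t\le s_{i+1}}\e\|PM(a+tv)-PM(a)\|^2\\
&\le CR^2(1+W)\frac{\log(2s_{i+1})}{s_i}.
\end{align*}
The sum over $i\ge0$ is at most $CR^2(1+W)s^{-1}\log(2s)$. Inserting this and \eqref{eq:large} into \eqref{eq:tau} proves the lemma.
\end{proof}

\subsection{Closing the Inequality and Passing to the Limit}\label{sec:limits}

\begin{proof}[\bf Proof of Theorems \ref{thm:SG} and \ref{thm:DG}]
Suppose first that Assumption \ref{as:finite} holds. Let $w(\rho)$ denote the left side of \eqref{eq:shell}. We may assume that the shell is nonempty, so that $\rho\ge\pi/L$.

If $\rho\le1/16$, let $R$ be the power of two with $1/\rho<R\le2/\rho$. Then $16\le R\le L$. For $k$ in the shell and $x$ in the support of $v$, we have $|k\cdot x|\le1$. So \eqref{eq:v} gives $\hat v(k)=\sum_xv_x\cos(k\cdot x)\ge cR^3$. Since also $\varepsilon(k)\ge cR^{-2}$, we find $|\widehat{\Delta v}(k)|\ge cR$. By \eqref{eq:linear} and Lemma \ref{lem:scale},
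\[
w(\rho)\le\frac C{R^2}\e\la(\Delta v\cdot\phi)^2\ra\le Cs^2+C(1+W)\frac{\log(2s)}s.
\]

If $\rho>1/16$, then $\varepsilon(k)\ge c$ on the shell. Let $e_0$ be the indicator of the origin. By \eqref{eq:linear} and \eqref{eq:thermal},
\[
w(\rho)\le C\e\la(\Delta e_0\cdot\phi)^2\ra=C\bigl(\e(e_0\cdot\nabla F)^2+6/\beta\bigr).
\]
The function $t\mapsto e_0\cdot\nabla F(a+te_0)$ has period $1$, mean zero over a period, and derivative at most $6$ by \eqref{eq:derivatives}. Its absolute value is therefore at most $6$, and $w(\rho)\le C$.

Taking the supremum over $\rho$, we conclude that for every $s\ge1$,
\[
W\le Cs^2+C(1+W)\frac{\log(2s)}s.
\]
Choose $s$, depending only on $\beta_0$, so that $C\log(2s)/s\le1/2$. Since $W$ is finite, this gives $W\le C$, which is \eqref{eq:shell}.

We now remove Assumption \ref{as:finite}. For a general $V$, its Fej\'er means are centered stationary Gaussian trigonometric polynomials that converge to $V$ uniformly almost surely. At finite $\beta$, the Gibbs averages of $|\hat\phi(k)|^2$ then converge almost surely. Fatou's lemma gives \eqref{eq:shell} with the same constant.

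For $\beta=\infty$, fix the potentials and let $F_\infty(a)=\min_{\psi\in\Omega}H_\Delta$. The function $F_\infty(a)-\frac12a\cdot\Delta a$ is finite and is a minimum of affine functions of $a$. It is therefore concave and differentiable almost everywhere. At a point of differentiability, every minimizer satisfies $\Delta\phi=\nabla F_\infty(a)$. Hence the minimizing $\phi^\circ$ is almost surely unique in both models. By Laplace's principle, the Gibbs law of $\phi^\circ$ converges weakly to the point mass at this minimizer as $\beta\to\infty$. Fatou's lemma again gives \eqref{eq:shell}.

Finally, in all cases translation invariance yields
\[
\e\la(\phi_x-\phi_y)^2\ra=\frac1{L^3}\sum_{k\in\Lambda^*}S(k)|1-e^{ik\cdot(x-y)}|^2\le\frac1{L^3}\sum_{k\in\Lambda^*}S(k)\min\bigl(4,|k|^2|x-y|^2\bigr).
\]
Let $x\ne y$. The region $|k|\ge1/|x-y|$ is covered by $C\log(2+|x-y|)$ dyadic shells, each of which contributes at most $C$. The remaining shells contribute a convergent geometric series. This proves \eqref{eq:log}.
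\end{proof}

\appendix
\section{Proof of the Tail and Maximum Bounds in Remark \ref{rem:main}}

Let $x\ne y$. Under Assumption \ref{as:finite}, $\phi_x-\phi_y$ is a nonzero linear function of the force $\Delta\phi$. By Lemma \ref{lem:logconcave} and Pr\'ekopa's theorem, it has an even log-concave density under $\e\la\cdot\ra$. So \eqref{eq:tail} follows from \eqref{eq:onedim} and \eqref{eq:log}. In both limits taken in Section \ref{sec:limits}, the averaged law of $\phi_x-\phi_y$ converges weakly. The event in \eqref{eq:tail} is open, so the bound passes to the limit.

A union bound over the at most $L^6$ pairs now gives
\[
\e\Bigl\la1\Bigl\{\max_{x,y}|\phi_x-\phi_y|>t\sqrt{K\log(2+L)}\Bigr\}\Bigr\ra\le\min(1,CL^6e^{-ct}).
\]
Integrating over $t\ge0$ proves the bound on the expected maximum.

{\footnotesize
\begin{thebibliography}{99}

\bibitem{AW} M. Aizenman and J. Wehr. Rounding effects of quenched randomness on first-order phase transitions. \emph{Comm. Math. Phys.} 130 (1990), 489--528.

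\bibitem{BGVV} S. Brazitikos, A. Giannopoulos, P. Valettas, and B.-H. Vritsiou. \emph{Geometry of Isotropic Convex Bodies}. American Mathematical Society, 2014.

\bibitem{CO} J. L. Cardy and S. Ostlund. Random symmetry-breaking fields and the XY model. \emph{Phys. Rev. B} 25 (1982), 6899.

\bibitem{Cha} S. Chatterjee. Spin glass phase at zero temperature in the Edwards-Anderson model. arXiv:2301.04112.

\bibitem{CKS} W.-K. Chen, H. Kim, and A. Sen. Disorder chaos in short-range, diluted, and L\'evy spin glasses. arXiv:2404.09409.

\bibitem{CT} M. G. Crandall and L. Tartar. Some relations between nonexpansive and order preserving mappings. \emph{Proc. Amer. Math. Soc.} 78 (1980), 385--390.

\bibitem{DHP} P. Dario, M. Harel, and R. Peled. Random-field random surfaces. arXiv:2101.02199.

\bibitem{DEHP} B. Dembin, D. Elboim, D. Hadas, and R. Peled. Minimal surfaces in random environment. arXiv:2401.06768.

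\bibitem{EK} R. Eldan and B. Klartag. Dimensionality and the stability of the Brunn-Minkowski inequality. \emph{Ann. Sc. Norm. Super. Pisa Cl. Sci.} 13 (2014), 975--1007.

\bibitem{Fisher} D. S. Fisher. Stability of elastic glass phases in random field XY magnets and vortex lattices in type-II superconductors. \emph{Phys. Rev. Lett.} 78 (1997), 1964.

\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn, and J. Ginibre. Correlation inequalities on some partially ordered sets. \emph{Comm. Math. Phys.} 22 (1971), 89--103.

\bibitem{GS} C. Garban and A. Sep\'ulveda. Statistical reconstruction of the Gaussian free field and KT transition. arXiv:2002.12284.

\bibitem{GLD} T. Giamarchi and P. Le Doussal. Elastic theory of flux lattices in the presence of weak disorder. \emph{Phys. Rev. B} 52 (1995), 1242.

\bibitem{KR} S. Karlin and Y. Rinott. Classes of orderings of measures and related correlation inequalities. I. Multivariate totally positive distributions. \emph{J. Multivariate Anal.} 10 (1980), 467--498.

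\bibitem{Kendall} D. G. Kendall. On the number of lattice points inside a random oval. \emph{Quart. J. Math.} 19 (1948), 1--26.

\bibitem{Kor} S. E. Korshunov. Replica symmetry breaking in vortex glasses. \emph{Phys. Rev. B} 48 (1993), 3969.

\bibitem{Larkin} A. I. Larkin. Effect of inhomogeneities on the structure of the mixed state of superconductors. \emph{Sov. Phys. JETP} 31 (1970), 784.

\bibitem{MMZ} D. McNamara, A. A. Middleton, and C. Zeng. Simulation of the zero-temperature behavior of a three-dimensional elastic medium. \emph{Phys. Rev. B} 60 (1999), 10062.

\bibitem{MLW} A. A. Middleton, P. Le Doussal, and K. J. Wiese. Measuring functional renormalization group fixed-point functions for pinned manifolds. \emph{Phys. Rev. Lett.} 98 (2007), 155701.

\bibitem{Murota} K. Murota. \emph{Discrete Convex Analysis}. SIAM, 2003.

\bibitem{Nat} T. Nattermann. Scaling approach to pinning: charge density waves and giant flux creep in superconductors. \emph{Phys. Rev. Lett.} 64 (1990), 2454.

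\bibitem{Prekopa} A. Pr\'ekopa. On logarithmic concave measures and functions. \emph{Acta Sci. Math. (Szeged)} 34 (1973), 335--343.

\bibitem{SVBO} U. Schulz, J. Villain, E. Br\'ezin, and H. Orland. Thermal fluctuations in some random field models. \emph{J. Stat. Phys.} 51 (1988), 1--27.

\bibitem{TD} J. Toner and D. P. DiVincenzo. Super-roughening: a new phase transition on the surfaces of crystals with quenched bulk disorder. \emph{Phys. Rev. B} 41 (1990), 632.

\bibitem{VF} J. Villain and J. F. Fernandez. Harmonic system in a random field. \emph{Z. Phys. B} 54 (1984), 139--150.

\end{thebibliography}}

\end{document}
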